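\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\OF}{\mathcal O_F}
\newcommand{\FR}{F_{\mathbb R}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\Kb}{\overline{\mathbb K}}
\newcommand{\E}{\mathbb E}
\newcommand{\Nm}{\mathbf N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fP}{\mathfrak P}
\newcommand{\ord}{\operatorname{ord}}

\title[Configuration Spaces and Torsion Bounds in $K$-Theory]
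{Configuration Spaces and Quasi-Polynomial Torsion Bounds in Algebraic $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R70, 19F27, 11R34, 11P55, 14G32}
\keywords{$K$-theory of integers, Galois cohomology, pure braid groups, smooth numbers, reciprocity laws}

\begin{document}

\begin{abstract}
Let $F$ be an arbitrary number field of degree $d$ and discriminant $D_F$. Assuming the generalized Riemann hypothesis, we prove that the torsion of $K_m(\OF)$ at the primes $p\le Q$ is annihilated by an integer of size at most $\exp((\log Q|D_F|)^C)$, where $C$ depends only on $m$ and $d$. Thus, at all the primes that Soul\'e's conjecture allows to occur, the exponent is quasi-polynomial in the discriminant, whereas the bounds coming from reduction theory are exponential. The proof uses integral points of the configuration space of the affine line and the Galois action on the pure braid group.
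\end{abstract}
\maketitle

\section*{Introduction}

Let $F$ be a number field of degree $d$, with ring of integers $\OF$ and discriminant $D_F$. Quillen proved that the groups $K_m(\OF)$ are finitely generated, and Borel computed their ranks. For odd $m$ their torsion is bounded in terms of $m$ and $d$. For even $m>0$ they are finite groups analogous to the class group, and it is natural to ask how they grow with the discriminant.

Soul\'e obtained general bounds from reduction theory, for $F=\mathbb Q$ in \cite{So99} and for all $F$ in \cite{So03}. They were improved by Bayer-Fluckiger, Emery and Houriet \cite{BEH}. Recently de la Torre Dur\'an \cite{dlT} proved, for totally real and CM fields, that
\[
\log\operatorname{card}_bK_m(\OF)_{\rm tors}\le e^{O(n^2d\log(nd))}\,|D_F|^{O(n^2)},\qquad n=2m+1,
\]
where $\operatorname{card}_b$ ignores the primes up to $b=dn+1$. These works count the cells of a complex that computes the homology of $\operatorname{GL}_n(\OF)$ and then apply Gabber's lemma. The number of cells is a power of $|D_F|$, so the resulting bound is exponential in a power of $|D_F|$, even at a single prime. Soul\'e expects much more \cite[Section~5.1]{So03}.

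\begin{conjecture}
For each $d\ge2$ there are constants $\alpha,\beta,\gamma$, with $\gamma$ independent of $d$, such that $|K_m(\OF)_{\rm tors}|\le\alpha|D_F|^{\beta m^\gamma}$ for all $m\ge1$ and all $F$ of degree $d$.
\end{conjecture}

The purpose of this paper is to remove the exponential in the discriminant by a different method. For an abelian group $A$, let $A_{\le Q}$ be the sum of its $p$-primary torsion subgroups for $p\le Q$. By GRH we mean the Riemann hypothesis for the Hecke $L$-functions of all number fields. Our main result, Theorem~\ref{main}, is the following.

\begin{introtheorem}
Assume GRH. For all $m,d\ge1$ there is a constant $C$ with the following property. For every number field $F$ of degree $d$ and every $Q\ge3$, the group $K_m(\OF)_{\le Q}$ has exponent at most
\[
\exp\bigl((\log Q|D_F|)^C\bigr)
\]
and order at most $\exp\bigl(Q\,(\log Q|D_F|)^C\bigr)$.
\end{introtheorem}

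Taking $Q$ to be a power of $|D_F|$ gives a quasi-polynomial bound for the exponent at all the primes permitted by the conjecture. Taking $Q$ to be a power of $\log|D_F|$ gives such a bound for the order. No condition is imposed on the signature or the Galois group of $F$, and the small primes omitted in the works above are included.

We do not prove the conjecture. Our result is conditional, we do not estimate $C$, and we do not exclude prime factors of more than quasi-polynomial size. For the exponent, Corollary~\ref{largest} shows that such prime factors are the only remaining obstacle to a quasi-polynomial bound. Table~\ref{table} summarizes the comparison.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\hline
Fields & Bound & Quantity & Its logarithm is at most\\
\hline
All & \cite{So03,BEH} & order, $p>b$ & $|D_F|^{O(1)}$\\
Totally real, CM & \cite{dlT} & order, $p>b$ & $|D_F|^{O(m^2)}$\\
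\hline
All & This work (GRH) & exponent, $p\le|D_F|^A$ & $(\log|D_F|)^{O(1)}$\\
All & This work (GRH) & order, $p\le(\log|D_F|)^A$ & $(\log|D_F|)^{O(1)}$\\
\hline
All & Conjecture & order & $O(\log|D_F|)$\\
\hline
\end{tabular}
\medskip
\caption{Bounds for $K_m(\OF)_{\rm tors}$, with $m$, $d$ and $A$ fixed.}
\label{table}
\end{table}

We briefly describe the argument. In degree two, a character of $K_2$ of a ring of $S$-integers gives a bilinear form which vanishes on $(x,1-x)$ for every solution of the $S$-unit equation. In degree $2j-2$ we replace the unit equation by the space of $N$ distinct points on a line. An integral point of this space gives a Galois cocycle with values in the pure braid group, and a character of $K_{2j-2}(\OF)$ imposes equations on the cocycle. These equations involve the factorizations of the differences of the points. They also involve unknowns coming from the odd $K$-groups, whose size we cannot control. For large $N$, however, the equations outnumber the unknowns. Eliminating the unknowns leaves a polynomial congruence among the factorizations alone, and Chebotarev's theorem shows that it is not trivial. This is Section~\ref{galois}. In Section~\ref{smooth} we use the circle method to show that no such polynomial relation holds over $\mathbb R$, even when only polylogarithmically many primes are allowed. Cramer's rule then bounds the modulus of the congruence.

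The equations are instances of the non-abelian reciprocity laws of Kim \cite{Kim}; see also Pridham \cite{Pri}. Our treatment of exponential sums follows Lagarias and Soundararajan \cite{LS}, who counted very smooth solutions of $a+b=c$ over $\mathbb Q$ under GRH, and uses an approximation by Ramanujan sums as in Heath-Brown \cite{HB}. The use of auxiliary primes to detect dual Selmer classes, and of an ultraproduct to discard denominators, is borrowed from the Taylor--Wiles method; see \cite{NT} and the work of Scholze and Pan discussed there.

\section{Preliminaries}

We assume GRH throughout. Until Theorem~\ref{main}, the field $F$ is totally imaginary. We write $D=|D_F|$, $h$ for the class number, $\varrho_F$ for the residue of $\zeta_F$ at $1$, and $\mathfrak d$ for the different. The norm of an ideal, or of an element of $\FR=F\otimes\mathbb R\cong\mathbb C^{d/2}$, is denoted by $\Nm$. We put $q_v=\Nm v$ for a prime $v$, and $\|\cdot\|$ is the maximum norm on $\FR$. Implied constants may depend on $d$ and on the parameters $j,N,\delta$ introduced below. We recall that $h$, the regulator and $\varrho_F^{\pm1}$ are at most $D^{O(1)}$.

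\subsection{$K$-Groups and Galois Cohomology}

Let $p$ be a prime, $\chi_p$ the cyclotomic character, and $S_p$ the set of primes of $F$ above $p$. For a finite set $T\supseteq S_p$, let $G_T$ be the Galois group of the maximal extension of $F$ unramified outside $T$. Let $G_v$ be the absolute Galois group of $F_v$. We write $(C^\bullet,\partial)$ for continuous cochains. The mapping fibre of $C^\bullet(G_T,M)\to\bigoplus_{v\mid p}C^\bullet(G_v,M)$ is denoted by $\widetilde C^\bullet(G_T,M)$, and its cohomology by $\widetilde H^\bullet$. We use the following standard facts; see \cite[Chapter~VIII]{NSW}, \cite[Theorem~VI.8.2]{Wei} and \cite[Section~5.4]{Nek}.

\begin{enumerate}[label=(G\arabic*)]
\item The group $G_T$ has $p$-cohomological dimension at most $2$. For $a\ge2$ the group $H^2(G_{S_p},\Z_p(a))\cong K_{2a-2}(\OF)\otimes\Z_p$ is finite. We denote its exponent by $p^{k_a(p)}$. The torsion of $H^2(G_{S_p},\Z_p(1))$ is killed by $h$. For $a\ge1$ the group $H^1(G_{S_p},\Z_p(a))$ has rank at most $2d$, and the order of its torsion is bounded in terms of $a$ and $d$.
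\item (Poitou--Tate duality.) The complex $\widetilde C^\bullet(G_{S_p},\Z_p(1-a))$ is quasi-isomorphic to $\operatorname{RHom}(C^\bullet(G_{S_p},\Z_p(a)),\Z_p)[-3]$.
\item (Localization.) For $a\ne1$, the cohomology of the cone of the inflation map $C^\bullet(G_{S_p},\Z_p(a))\to C^\bullet(G_T,\Z_p(a))$ is $\bigoplus_{v\in T\setminus S_p}\Z_p/(q_v^{|a-1|}-1)$. The same holds for $\widetilde C^\bullet$.
\end{enumerate}

\subsection{Consequences of GRH}

Let $w$ be a fixed smooth function supported in $[-1,1]$, and put $\widehat w(\tau)=\int w(t)\exp(i\tau t)\,dt$. Let $\chi$ be a unitary id\`ele class character of $F$ with analytic conductor $\mathfrak C(\chi)$. The explicit formula \cite[Theorem~5.11]{IK} gives
\begin{equation}\label{explicit}
\sum_{v\text{ unramified}}\frac{\log q_v}{q_v}\,w\Bigl(\log\frac{q_v}y\Bigr)\chi(v)
=y^{i\tau}\widehat w(\tau)+O\bigl(y^{-1/2}\log(y\,\mathfrak C(\chi))\bigr).
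\end{equation}
The main term is present only when $\chi$ is the \emph{norm character} $v\mapsto q_v^{i\tau}$.

Let $L/F$ be Galois with group $\Gamma$, and let $\mathcal C\subseteq\Gamma$ be stable under conjugation. By \cite[Th\'eor\`eme~4 and Proposition~6]{Ser}, the number of primes of norm at most $B$ with Frobenius in $\mathcal C$ is
\begin{equation}\label{cheb}
\frac{|\mathcal C|}{|\Gamma|}\operatorname{Li}(B)+O\Bigl(|\Gamma|B^{1/2}\log\Bigl(BD|\Gamma|\prod_{v\text{ ramified}}q_v\Bigr)\Bigr).
\end{equation}

\subsection{The Configuration Space and Its Integral Points}\label{config}

Fix $N\ge3$. Let $\mathcal E$ be the set of \emph{edges} $e=(s,t)$ with $1\le s<t\le N$. Let $X\subset\mathbb A^N$ be the complement of the diagonals $x_s=x_t$, with base point $(1,2,\dots,N)$. For $e=(s,t)$, put $\omega_e(x)=(x_s-x_t)/(s-t)$.

\begin{definition}
A \emph{system} is a family $S=(S_e)_{e\in\mathcal E}$ of pairwise disjoint finite sets of primes of $F$ not dividing $N!$. We also write $S$ for their union. Let $X(S)$ be the set of $x\in X(F)$ such that $\omega_e(x)$ is an $S_e$-unit for every $e$.
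\end{definition}

Fix a reduced basis of fundamental units and, for each prime $v$, a generator $\pi_v$ of $v^h$ of least height. Let $I(S)$ be the set of pairs $(e,\pi)$, where $\pi$ is a fundamental unit or $\pi=\pi_v$ with $v\in S_e$. For $x\in X(S)$, define $z(x)\in\Z^{I(S)}$ by
\[
\omega_e(x)^h=(\text{root of unity})\cdot\prod_\pi\pi^{z_{e,\pi}(x)}.
\]
The logarithmic height of $\pi_v$ is at most $D^{O(1)}\log q_v$, and the height of a unit of infinite order is bounded below. Hence
\begin{equation}\label{zbound}
|z_{e,\pi}(x)|\le D^{O(1)}y\qquad\text{if }x\in\OF^N,\ \|x\|\le\exp(y),\ y\ge1.
\end{equation}

\begin{definition}
Let $M_\delta(S)$ be the least positive integer, if there is one, with the following property. Over any commutative ring, it kills every polynomial of degree at most $\delta$ which vanishes at $z(x)$ for all $x\in X(S)$.
\end{definition}

Fix $j\ge2$. Let $U$ be the quotient of class $j$ of the unipotent completion over $\mathbb Q$ of the pure braid group $\pi_1(X(\mathbb C))$, and let $\fn$ be its Lie algebra. Choose a linear splitting $\fn=\fn_1\oplus\dots\oplus\fn_j$ of the lower central series. The loops $t_e$ around the diagonals form a basis of $\fn_1$ and generate the associated graded Lie algebra. By \cite{FR}, $\dim\fn_a$ is the sum of the corresponding dimensions for the free groups of ranks $1,\dots,N-1$. Therefore
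\begin{equation}\label{growth}
\dim\fn_a\sim\frac{N^{a+1}}{a(a+1)}\qquad(N\to\infty).
\end{equation}

The scheme $X\cong M_{0,N+1}\times\mathbb G_m\times\mathbb A^1$ has a normal crossings compactification over $\Z$. The theory of its pro-$p$ fundamental group and of torsors of paths \cite{Del} gives the following.
\begin{enumerate}[label=(P\arabic*)]
\item The Galois group of $F$ acts on $U(\mathbb Q_p)$ and preserves the closure $U_p$ of the image of the braid group. The action is unramified outside $pN!$, and it is $\chi_p^a$ on the $a$-th graded piece.
\item A point $x\in X(S)$ gives a continuous cocycle with values in $U_p$, unramified outside $S$ and $pN!$. Its image in $\fn_1\otimes\mathbb Q_p(1)$ represents the Kummer class of $\sum_e\omega_e(x)\otimes t_e$.
\end{enumerate}
In a fixed basis of $\fn$, the logarithms of elements of $U_p$ and the matrices of the Galois action have denominators dividing an integer that depends only on $N$ and $j$.

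\section{Smooth Configurations}\label{smooth}

Put $b=|\mathcal E|$ and $\epsilon=(100d)^{-1}(100b)^{-b}$. In this section $y$ is large and
\[
\log D\le y^{\epsilon/2},\qquad y^\epsilon\le\log H\le2y^\epsilon,\qquad\lambda=H^{1/d}.
\]
Thus $D$ and $y$ are $H^{o(1)}$. Here and below, $o(1)$ tends to $0$ as $y\to\infty$, uniformly in $F$ and in all the ideals involved. A quantity is \emph{negligible} if it is $O(H^{-J})$ for every $J$.

Fix smooth, even, non-negative functions $w_e$, $e\in\mathcal E$, of integral $1$ and with pairwise disjoint supports in $[-1,1]$. Let $\mathsf m_e$ be the probability measure on primes proportional to $w_e(\log(q_v/y))\,q_v^{-1}\log q_v$, and let $P_e$ be its support. By \eqref{explicit} we have $\mathsf m_e(v)\ll y^{-1}\log y$. So the primes dividing an ideal $\fq$ with $\Nm\fq\le H$ have total mass $O(y^{-1+\epsilon})$. If the conductor of $\chi$ divides $\fq$ and $\mathfrak C(\chi)\le H^{O(1)}$, then
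\begin{equation}\label{charsum}
\sum_{v\nmid\fq}\mathsf m_e(v)\chi(v)=y^{i\tau}\widehat w_e(\tau)+O(y^{-1/2+\epsilon}),
\end{equation}
again with a main term only for norm characters.

\subsection{Exponential Sums}

Fix an edge $e$. A \emph{datum} consists of an integral ideal $\ft$ and an integer $u$ with
\[
\Nm\ft\le H^\epsilon,\qquad|u\log y+\log\Nm\ft-\log H|\le\log^2y .
\]
It defines the random ideal $\fa=\ft\fp_1\cdots\fp_u$, where the $\fp_l$ are independent with law $\mathsf m_e$. Note that $u\asymp y^\epsilon/\log y$ and $y^u\ge H^{1-\epsilon-o(1)}$. For a fixed $\Psi\in C_c^\infty(\FR^\times)$, put
\[
f(a)=\Pr[\fa=a\OF]\,\Psi(a/\lambda),\qquad a\in\OF .
\]

Let $\mathbf e(a)=\exp(2\pi i\operatorname{Tr}a)$ and $\widehat f(\alpha)=\sum_af(a)\mathbf e(\alpha a)$. We normalize the measure $da$ on $\FR$ so that $\OF$ has covolume $1$. An element $\gamma\in F/\mathfrak d^{-1}$ defines a character $\mathbf e_\gamma$ of $\widehat{\mathcal O}_F$ extending $a\mapsto\mathbf e(\gamma a)$. Let $\fq$ be its conductor and $q(\gamma)=\Nm\fq$. Let $c_\fa(\gamma)$ be the average of $\mathbf e_\gamma$ over the generators of $\fa\widehat{\mathcal O}_F$. This is the normalized Ramanujan sum $\mu(\fq')/\varphi(\fq')$, where $\fq'=\fq/\gcd(\fq,\fa)$.

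Fix a non-negative $g\in C_c^\infty(\mathbb R)$ of integral $1$, and put $g_R(t)=Rg(Rt)$. Our model for $f$ is $\nu=\E\,\nu_\fa$, where
\[
\nu_\fa(a)=\frac{\Psi(a/\lambda)\,g_R(\log\Nm a-\log\Nm\fa)}{\varrho_F\,\Nm a}\sum_{q(\gamma)\le R}c_\fa(\gamma)\,\mathbf e(-\gamma a).
\]

\begin{lemma}\label{fourier}
Suppose $H^{100\epsilon}\le R\le H^{1/(100d)}$. Then
\[
\|f\|_\infty\ll H^{-1+2\epsilon},\qquad\|\nu\|_\infty\ll R^4H^{-1},\qquad\|\widehat f-\widehat\nu\|_\infty\ll R^{-1/3}.
\]
\end{lemma}

\begin{proof}
An ideal has probability at most $u!\,(\max\mathsf m_e)^u\le O(y^{-1+\epsilon})^u$, which gives the first bound. The second holds because at most $R^{2+o(1)}$ elements $\gamma$ have $q(\gamma)\le R$. For the third, put
\[
J(\gamma,\beta)=\frac1{\varrho_F}\,\E\Bigl[c_\fa(\gamma)\int\Psi(a/\lambda)\,\mathbf e(\beta a)\,g_R(\log\Nm a-\log\Nm\fa)\frac{da}{\Nm a}\Bigr].
\]
By Poisson summation, $\widehat\nu(\alpha)$ is the sum of the $J(\gamma,\beta)$ with $q(\gamma)\le R$ and $\gamma+\beta\equiv\alpha\bmod\mathfrak d^{-1}$. Integration by parts shows that $J(\gamma,\beta)$ is negligible when $\lambda\|\beta\|>R^2$, and so is the sum of all such terms. At most one term remains, because a nonzero element of $(\fq_1\fq_2\mathfrak d)^{-1}$ with $\Nm\fq_1,\Nm\fq_2\le R$ has norm at least $(R^2D)^{-1}$. Moreover $|c_\fa(\gamma)|\ll(\Nm\fq')^{-1/2}$, so that for $q(\gamma)\le H$
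\[
\E|c_\fa(\gamma)|\ll q(\gamma)^{-1/2}(\Nm\ft)^{1/2}\bigl(1+O(y^{-1/2+\epsilon})\bigr)^u\ll q(\gamma)^{-1/2}H^{\epsilon/2}.
\]
Hence $J(\gamma,\beta)\ll R^{-1/3}$ when $R<q(\gamma)\le H$.

Put $\langle\beta\rangle=\prod_\sigma(1+\lambda|\beta_\sigma|)$, the product being over the $d$ embeddings of $F$. By Minkowski's theorem, for any $\alpha$ there are $a_1\in\OF\setminus\{0\}$ and $a_2\in\mathfrak d^{-1}$ with $\|a_1\|\ll\lambda^{1/2}$ and $\|a_1\alpha-a_2\|\le\lambda^{-1/2}$. Taking $\gamma=a_2/a_1$ gives $\alpha=\gamma+\beta$ with $q(\gamma)\langle\beta\rangle\ll H^{1/2}$. It therefore suffices to prove that
\begin{equation}\label{arc}
\widehat f(\gamma+\beta)=J(\gamma,\beta)+O(R^{-1/2})\qquad\text{if }q(\gamma)\langle\beta\rangle\le H^{3/5}.
\end{equation}

Fix local uniformizers, and let $\varpi_\fa$ be the corresponding finite id\`ele generating $\fa$. Define a function on the id\`eles, supported on $\widehat{\mathcal O}_F^\times\times\FR^\times$, by
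\[
\Xi_\fa(k,a)=\mathbf e_\gamma(\varpi_\fa k)\,\Psi(a)\,\mathbf e(\lambda\beta a).
\]
It depends only on the part of $\fa$ at the primes dividing $\fq$. Give $\widehat{\mathcal O}_F^\times$ volume $1$ and $\FR^\times$ the measure $da/\Nm a$. Fourier inversion on the id\`ele class group gives
\begin{equation}\label{inversion}
\widehat f(\gamma+\beta)=\E\sum_{a\in F^\times}\Xi_\fa(a\varpi_\fa^{-1}\lambda^{-1})
=\E\int\widehat\Xi_\fa(\chi)\,\chi(\varpi_\fa\lambda)\,d\chi ,
\end{equation}
where $\widehat\Xi_\fa(\chi)=\int\Xi_\fa\chi$ and $\lambda$ is viewed in $\FR^\times$. Only characters of conductor dividing $\fq$ occur. The transform decays rapidly as soon as the parameter of some $\chi_\sigma$ exceeds $1+\lambda|\beta_\sigma|$.

A fixed compact subset of $\FR^\times$ contains $O(1)$ units. Plancherel's formula on the id\`ele class group therefore gives $\int|\widehat\Xi_\fa|^2d\chi\le H^{o(1)}$. Apply the same formula to the indicator function of the set where $k\equiv1\bmod\fq$ and $|a_\sigma-1|\le c/T_\sigma$, with $c$ small. It shows that the characters of conductor dividing $\fq$ with parameters at most $T_\sigma$ have measure at most $H^{o(1)}q(\gamma)\prod_\sigma T_\sigma$. Thus the characters with $\mathfrak C(\chi)>H^{10}$ are negligible, and by Cauchy--Schwarz
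\[
\int|\widehat\Xi_\fa|\,d\chi\le H^{o(1)}\bigl(q(\gamma)\langle\beta\rangle\bigr)^{1/2}\le H^{3/10+o(1)}.
\]

Consider the characters in \eqref{inversion} other than the norm characters with $|\tau|\le y$. Fix the set of indices $l$ with $\fp_l\mid\fq$, and fix those $\fp_l$. This determines $\Xi_\fa$, and we can sum over each remaining $\fp_l$ by \eqref{charsum}. By the binomial theorem, the total contribution of these characters is at most
\[
H^{3/10+o(1)}\bigl(O(y^{-1+\epsilon})+O(y^{-1/2+\epsilon})\bigr)^u\ll H^{-1/10}.
\]
On the norm characters we have $d\chi=d\tau/(2\pi\varrho_F)$, and the integrand is
\[
c_\fa(\gamma)\int\Psi(a/\lambda)\,\mathbf e(\beta a)\,(\Nm\fa/\Nm a)^{i\tau}\frac{da}{\Nm a}.
\]
Multiplying by $\widehat g(\tau/R)$, integrating over all $\tau$ and taking the expectation gives $J(\gamma,\beta)$. For $|\tau|\le y$ the extra factor is $1+O(y/R)$, and the range $|\tau|>y$ is bounded as before. This proves \eqref{arc}.
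\end{proof}

\subsection{Counting Configurations}

For the rest of this section, $S$ is a system satisfying
\begin{equation}\label{hypS}
P_e\subseteq S_e\ \text{ for all }e,\qquad y/3\le q_v\le\exp(y^{\epsilon/2})\ \text{ for all }v\in S.
\end{equation}
For each edge $e=(s,t)$ take a datum $(\ft_e,u_e)$, where $\ft_e$ is $(s-t)$ times an integral ideal supported on $S_e$. Let $\fa_e$ be the associated random ideals, taken independent. Fix a nonzero, non-negative $\Phi\in C_c^\infty(X(\FR))$ of the form $\prod_s\Phi_s(x_s)$, and put
\[
Z=\sum_{x\in\OF^N}\Phi(x/\lambda)\prod_{e=(s,t)}\Pr\bigl[\fa_e=(x_s-x_t)\OF\bigr].
\]

\begin{lemma}\label{count}
We have $Z=(1+o(1))\,Z_0\prod_eu_e^{-1/2}$, where $Z_0>0$ does not depend on the data $(\ft_e,u_e)$.
\end{lemma}

\begin{proof}
Take $\Psi$ equal to $1$ on the differences that occur in the support of $\Phi$. Number the edges from $1$ to $b$ and put $R_e=H^{(100b)^e\epsilon}$. We replace the functions $f_e$ by their models $\nu_e$ of level $R_e$, in increasing order of $e$. When all variables other than $x_s,x_t$ are fixed, the factors not attached to $e=(s,t)$ form a function of $x_s$ times a function of $x_t$. Each variable takes $O(H)$ values. By Plancherel's formula and Lemma~\ref{fourier}, the error at step $e$ is
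\[
\ll H^{N-b+2b\epsilon}R_e^{-1/3}\prod_{e'<e}R_{e'}^4\ll H^{N-b-\epsilon}.
\]

Now fix the ideals $\fa_e$, expand the functions $\nu_{\fa_e}$ and apply Poisson summation in $x$. A nonzero frequency has size at least $(D\prod_eR_e)^{-1/d}$, so its contribution is negligible. The zero frequency occurs when $(\gamma_e)$ is a \emph{flow}, that is, when its signed sum at every vertex vanishes. Up to a negligible error we obtain
\begin{equation}\label{model}
\mathfrak S\cdot\int\Phi(x/\lambda)\prod_e\frac{g_{R_e}(\log\Nm(x_s-x_t)-\log\Nm\fa_e)}{\varrho_F\,\Nm(x_s-x_t)}\,dx,
\end{equation}
where $\mathfrak S$ is the sum of $\prod_ec_{\fa_e}(\gamma_e)$ over the flows with $q(\gamma_e)\le R_e$.

Without the truncation, $\mathfrak S$ is an Euler product. At $v\mid N!$ its factor has boundedly many terms and does not depend on the $\fa_e$. Let $v\nmid N!$. Then $v$ divides at most one $\fa_e$. A $v$-primary flow with nonzero weight is killed by $v$ on all the other edges, hence on every edge. There are at most $q_v^{l-2}$ such flows with a given nonempty support of size $l$. So the nonzero flows contribute $O(q_v^{-2})$ in absolute value, or $O(q_v^{-1})$ if $v$ divides some $\fa_e$. There are $O(y^\epsilon)$ primes of the second kind, and they have $q_v\ge y/3$. The product thus stays absolutely bounded when the nonzero flows at $v$ are weighted by $q_v^{1/2}$. Hence the truncation costs $O(R_1^{-1/2})$, and
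\[
\mathfrak S=\mathfrak S_0+o(1),
\]
where $\mathfrak S_0$ is the full product for the ideals $\fa_e=(s-t)$. The factor of $\mathfrak S_0$ at $v$ is the density of the $x\in\mathcal O_v^N$ with $\ord_v(x_s-x_t)=\ord_v(s-t)$ for all edges, divided by the product of the densities of the separate conditions. The base point satisfies these conditions, so the factor is bounded below when $q_v$ is bounded. Therefore $\mathfrak S_0\asymp1$.

It remains to average \eqref{model} over the $\fa_e$. For $L=\log H+O(1)$ we have
\[
\E\,g_{R_e}(L-\log\Nm\fa_e)=\frac1{2\pi}\int\widehat g(\tau/R_e)\exp(-i\tau L)(\Nm\ft_e)^{i\tau}\Bigl(\sum_v\mathsf m_e(v)q_v^{i\tau}\Bigr)^{u_e}d\tau .
\]
We use \eqref{charsum} and $u_ey^{-1/2+\epsilon}=o(1)$. Write $\widehat w_e(\tau)=1-\varsigma_e^2\tau^2/2+O(\tau^4)$. The range $|\tau|\le u_e^{-1/3}$ gives $(1+o(1))(2\pi u_e\varsigma_e^2)^{-1/2}$. The rest of the range $|\tau|\le y$ gives $O(y\exp(-cu_e^{1/3}))$ for some $c>0$. The range $y\le|\tau|\le H$ gives $O(H^{-1/3})$, and the tail is negligible. This proves the formula with $Z_0=H^{N-b+o(1)}$, and the main term dominates the errors above.
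\end{proof}

\subsection{Zariski Density of the Factorizations}

\begin{theorem}\label{density}
Let $\delta\ge1$, and let $y$ be large in terms of $d$, $N$ and $\delta$. Suppose that $\log D\le y^{\epsilon/2}$ and that $S$ satisfies \eqref{hypS}. Then $M_\delta(S)$ exists and
\[
\log M_\delta(S)\le(y+|S|)^{O(1)}.
\]
\end{theorem}

\begin{proof}
We show that no nonzero real polynomial $P$ of degree at most $\delta$ vanishes at $z(x)$ for all $x\in X(S)\cap\OF^N$ with $\|x\|\le\exp(y)$. The matrix of values of the monomials at these points then has a nonzero maximal minor. The theorem follows from Cramer's rule, Hadamard's inequality and \eqref{zbound}.

Suppose that $P$ exists. By Dirichlet's unit theorem we may use the coordinates $n_v=\ord_v\omega_e$, for $v\in S_e$, and $L_{e,\sigma}=\log|\sigma\omega_e|^2$, for the infinite places $\sigma$. They are subject to one product formula for each edge. Extend $P$ to the whole $(n,L)$-space by requiring it to be invariant under translation of $n$ by multiples of the vectors $\mathsf m_e=(\mathsf m_e(v))_v$. Put
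\[
\widetilde P(r,\ell,L')=P\Bigl(\bigl(y^\epsilon r_v/\log q_v\bigr)_v,\ \bigl(2y^\epsilon\ell/d+L'_{e,\sigma}\bigr)_{e,\sigma}\Bigr),
\]
and scale $P$ so that the largest coefficient of $\widetilde P$ has absolute value $1$. On a bounded set for the $\ell^1$-norm, $\widetilde P$ is bounded and Lipschitz, with constants independent of the number of variables.

For $\zeta\in X(\FR)$, put $L'(\zeta)=(\log|\omega_e(\zeta)_\sigma|^2)_{e,\sigma}$. Fix $\zeta$, a number $\ell\in[1,2]$ and a small $\eta>0$. Let $r$ be a non-negative vector with at most $\delta$ nonzero entries and $\|r\|_1\le\epsilon/2$. We claim that
\begin{equation}\label{small}
\widetilde P(r,\ell,L'(\zeta))=O(\eta)+o(1).
\end{equation}
Take $\log H=y^\epsilon\ell$, and take $\Phi$ supported within $\eta$ of $\zeta$. Put
\[
\ft_e=(s-t)\prod_{v\in S_e}v^{\lfloor y^\epsilon r_v/\log q_v\rfloor},\qquad u_e=\Bigl\lfloor\frac{\log(H/\Nm\ft_e)}{\log y}\Bigr\rfloor .
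\]
Consider the pairs $(x,(\fp_{e,l}))$ with $\fa_e=(x_s-x_t)\OF$ for all $e$, and give such a pair the probability $Z^{-1}\Phi(x/\lambda)\prod\mathsf m_e(\fp_{e,l})$. Under this law, any $\delta$ or fewer of the $\fp_{e,l}$ take prescribed values with $1+o(1)$ times the probability they would have if they were independent. Indeed, prescribing them amounts to moving them into the ideals $\ft_e$, and Lemma~\ref{count} applies to the new data.

Every $x$ that occurs belongs to $X(S)$. Its coordinates are
\[
\Bigl(r+o(1)+\sum_{e,l}V_{e,l},\ \ell,\ L'(\zeta)+O(\eta)\Bigr),
\]
where $V_{e,l}$ has the single nonzero entry $y^{-\epsilon}\log\Nm\fp_{e,l}=O(1/u_e)$, in position $\fp_{e,l}$. The polynomial $\widetilde P$ vanishes there. Expand it in the vectors $V_{e,l}$ and take the expectation. The terms with a repeated index $(e,l)$ contribute $o(1)$. In the other terms we may treat the $V_{e,l}$ as independent, at a total cost $o(1)$. So we may replace each $V_{e,l}$ by its mean under $\mathsf m_e$. Since $\widetilde P$ is invariant under translation by these means, \eqref{small} follows.

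The functions $L'(\zeta)_{e,\sigma}$ are algebraically independent. To see this, treat $\zeta$ and $\bar\zeta$ as independent variables. Analytic continuation around the diagonals then adds arbitrary independent multiples of $2\pi i$ to them. Hence there is a finite set of points $\zeta$, depending only on $d$, $N$ and $\delta$, such that the values at the $L'(\zeta)$ determine a polynomial of degree at most $\delta$. Each monomial of $\widetilde P$ involves at most $\delta$ of the variables $r_v$. By \eqref{small} and interpolation on a fixed grid, its coefficient is $O(\eta)+o(1)$. For $\eta$ small and $y$ large this contradicts the normalization.
\end{proof}

\section{Bounds on Galois Cohomology through Reciprocity}\label{galois}

Fix $j\ge2$. By \eqref{growth} we can fix $N$ such that
\begin{equation}\label{choiceN}
\dim\fn_j>2d\sum_{a<j}\dim\fn_a .
\end{equation}
For a system $S$ such that $M_n(S)$ exists, put
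\[
\Delta_n(S)=n!\,h\,M_n(S)\prod_{v\in S\text{ or }v\mid N!}\ \prod_{a=1}^j(q_v^a-1).
\]
Let $S^0$ be a system, and let $B$ exceed the norms of its primes. The \emph{random chain} $S^0,S^1,\dots,S^n$ is defined as follows. To pass from $S^r$ to $S^{r+1}$, add to each $S^r_e$ one prime of norm in $(B,2B]$. All these primes are chosen uniformly and independently.

\begin{theorem}\label{local}
There is an integer $n\ge1$, depending only on $d$ and $j$, with the following property. Let $p$ be a prime and $\mu\ge0$ an integer with $k_a(p)\le\mu$ for $2\le a<j$. Suppose that $|S_e^0|>d$ for all $e$ and that $B\ge(pD)^n$. Suppose that, with probability at least $1-1/n$, every $S^r$ is a system with $\ord_p\Delta_n(S^r)\le\mu$. Then $k_j(p)\le n\mu$.
\end{theorem}

The proof occupies the rest of this section. Suppose that for every $n$ there is a counterexample $(F,p,\mu,S^0,B)$, and write $k=k_j(p)>n\mu$. Call a system $S$ \emph{good} if $\ord_p\Delta_n(S)\le\mu$. Let $\Sigma$ consist of the primes dividing $pN!$, the primes of $S^0$, and the primes of norm in $(B,2B]$ with $\ord_p(q_v^a-1)\le\mu$ for $1\le a\le j$. For $n\ge2$ the system $S^0$ is good, so these inequalities hold for every $v\in\Sigma$.

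\subsection{The Field of Coefficients}

Fix a non-principal ultrafilter on the set of indices $n$. From now on a prime, a system, a point or an element of a Galois group means a sequence of such objects, taken modulo the ultrafilter. A set is called \emph{finite} if its size is bounded independently of $n$.

The ultraproduct $O$ of the rings $\Z_p$ is a valuation ring. Let $\fP$ be the prime ideal of elements whose valuation exceeds $l\mu$ for every fixed integer $l\ge0$. Then $p^k\in\fP\subseteq pO$. Put
\[
\K=\operatorname{Frac}(O/\fP)=(O/\fP)[p^{-\mu}].
\]
This field has characteristic $0$, because $\ord_p(n!)\le\mu$. The numbers $h$ and $q_v^a-1$, for $v\in\Sigma$ and $1\le a\le j$, are nonzero in $\K$. For $v\mid p$ the group $\chi_p(G_v)$ contains $2^{d!}$ or $3^{d!}$, so its image in $\K$ is infinite.

We define cochains over $\K$ by taking the ultraproduct of the continuous $\Z_p$-valued cochains and tensoring with $\K$. They may be regarded as functions, since a continuous function on a compact group attains its least valuation. We obtain cochains with values in finite-dimensional spaces over $\K$ or $\Kb$ by extension of scalars. All Galois modules below have such cochains as matrix coefficients, and their cohomology is computed with these cochains. After multiplication by a power of $p^\mu$, an identity between cochains over $\K$ is a sequence of congruences modulo $p^{k'}$ for some $p^{k'}\in\fP$.

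\begin{lemma}\label{coh}
Let $S_p\subseteq T\subseteq\Sigma$.
\begin{enumerate}[label=(\roman*)]
\item For $2\le a<j$ we have $H^2(G_T,\K(a))=0$. The space $Z^1(G_T,\K(a))$ is finite-dimensional and independent of $T$.
\item For $1\le a<j$ we have $\dim\widetilde H^2(G_T,\K(1-a))\le2d$.
\item For $v\in\Sigma\setminus S_p$ and $1\le a<j$ we have $H^\bullet(G_v,\K(-a))=0$. Every class in $H^1(G_v,\K)$ is unramified.
\item There is a cocycle $\theta\in Z^1(G_{S_p},\Z/p^k(1-j))$ which is a coboundary $\partial\theta_v$ on $G_v$ for every $v\in\Sigma$, and which is not a coboundary over $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cochain complexes are torsion-free, so the universal coefficient theorem over the valuation ring $O$ applies. Torsion killed by a fixed power of $p^\mu$ contributes nothing over $\K$. Now (i) and (ii) follow from (G1)--(G3). For $v\nmid p$, the cohomology of $G_v$ with coefficients in $\Z_p(-a)$ is built from that of the residue field with coefficients in $\Z_p(-a)$ and $\Z_p(-a-1)$. This gives (iii).

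By (G2), the group $\widetilde H^2(G_{S_p},\Z_p(1-j))$ has a direct summand $\Z/p^k$. This summand gives a class modulo $p^k$ with nonzero image in $\widetilde H^1(G_{S_p},\K(1-j))$. The latter group injects into $H^1(G_{S_p},\K(1-j))$, because the local groups $H^0$ vanish. At $v\nmid p$ the class is unramified, so its restriction is killed by $q_v^{j-1}-1$. Multiplying it by $p^\mu$ gives (iv).
\end{proof}

\subsection{An Equation Satisfied by Integral Points}

For $c\in Z^2(G_\Sigma,\Z_p(j))$, choose a cochain $\eta$ with $\partial\eta=\theta\cup c$, and put
\begin{equation}\label{phi}
\phi(c)=\sum_{v\in\Sigma}\operatorname{inv}_v(\theta_v\cup c-\eta)\in\Z/p^k .
\end{equation}
This is the Poitou--Tate pairing with $\theta$. By the global reciprocity law it is independent of $\eta$. It is linear and vanishes on coboundaries. The same formula computes its extension to cocycles over $\Kb$.

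The modules of coboundaries in degrees $2$ and $3$ for $\Z_p(a)$, $2\le a\le j$, are $p$-adically complete and torsion-free. They are therefore topologically free, and the differentials split over their images. So $\phi$ extends to a $\Z_p$-linear map on $C^2(G_\Sigma,\Z_p(j))$. For $2\le a<j$, the group $H^2(G_\Sigma,\Z_p(a))$ is killed by $p^{2\mu}$. Hence there is a $\Z_p$-linear map
\[
s_a\colon C^2(G_\Sigma,\Z_p(a))\longrightarrow p^{-2\mu}C^1(G_\Sigma,\Z_p(a))
\]
with $\partial s_a(c)=c$ for every cocycle $c$. We make these choices for each $n$, and then extend scalars to $\Kb$. Since $H^3$ vanishes, the $2$-cocycles over $\Kb$ are spanned by integral ones, so the identity $\partial s_a(c)=c$ persists.

Write a cochain with values in $U$ as $\xi=\exp(\xi_1+\dots+\xi_j)$, with $\xi_a$ valued in $\fn_a$. The cocycle condition reads
\[
\partial\xi_a+\Omega_a(\xi_1,\dots,\xi_{a-1})=0\qquad(1\le a\le j).
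\]
Here $\partial$ is the differential for the twist $a$, and $\Omega_a(g,g')$ is a fixed rational polynomial in the values of $\xi_1,\dots,\xi_{a-1}$ at $g$ and $g'$ and in the matrix of $g$ on $\fn$. If the equations of index less than $a$ hold, then $\Omega_a$ is a $2$-cocycle, namely the usual obstruction to lifting.

Let $[\pi]$ be a Kummer cocycle of $\pi$. Let $\mathcal Y$ be the finite-dimensional space $\bigoplus_{2\le a<j}Z^1(G_\Sigma,\Kb(a))\otimes\fn_a$. For variables $z=(z_{e,\pi})$ and $Y=(Y_a)\in\mathcal Y$, define
\begin{equation}\label{recursion}
\xi_1=h^{-1}\sum z_{e,\pi}[\pi]\,t_e,\qquad\xi_a=Y_a-s_a\Omega_a\quad(2\le a<j).
\end{equation}
This gives a cocycle $\xi(z,Y)$ with values in $U/\exp\fn_j$. Every such cocycle with the given $\xi_1$ arises for some $Y$. Put
\[
\rho(z,Y)=\phi(\Omega_j)\in\fn_j\otimes\Kb .
\]
As a function of $Y$, this is a polynomial map of bounded degree. Let $\mathbf c(z)$ be its vector of coefficients, which lies in a fixed finite-dimensional affine space. We write $\rho(z,Y)=\rho_{\mathbf c(z)}(Y)$. The maps $s_a$ and $\phi$ were chosen for each $n$. Hence, up to a fixed power of $p^\mu$, each coordinate of $\mathbf c(z)$ is given by a sequence of polynomials in $z$ of bounded degree over $\Z/p^k$. In particular, $\mathbf c(z)$ and \eqref{recursion} make sense both for finitely supported vectors $z$ over $\Kb$ and for sequences of integer vectors such as $z(x)$.

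For a system $S\subseteq\Sigma$, let $V(S)$ be the $\Kb$-vector space whose basis is the ultraproduct of the sets $I(S)$. Let $\mathcal W(S)$ be the Zariski closure of $\mathbf c(V(S))$. The closures of the images of the finite-dimensional coordinate subspaces form a directed family of irreducible varieties defined over $\K$. So $\mathcal W(S)$ is one of them.

\begin{lemma}\label{solvable}
Let $S\subseteq\Sigma$ be a good system. The points $\mathbf c\in\mathcal W(S)$ for which $\rho_{\mathbf c}$ has a zero are Zariski dense in $\mathcal W(S)$.
\end{lemma}

\begin{proof}
Let $x\in X(S)$. By (P2), it gives a cocycle with values in $U(\K)$. After changing this cocycle by a coboundary, we may assume that its first component is given by \eqref{recursion} with $z=z(x)$. Then $\Omega_j=-\partial\xi_j$, so $\rho(z(x),Y)=0$ for some $Y$.

It remains to show that the points $\mathbf c(z(x))$ have closure $\mathcal W(S)$. Let $A$ be a polynomial over $\K$. Up to a power of $p^\mu$, the function $A\circ\mathbf c$ is given by a sequence of polynomials $P_n$ of bounded degree in the variables $I(S)$. The polynomial $A$ vanishes on $\mathcal W(S)$ if and only if the sequence of contents of the $P_n$ lies in $\fP$. In that case $A$ vanishes at every $\mathbf c(z(x))$. Conversely, suppose that $A$ vanishes at every $\mathbf c(z(x))$. For each $n$ choose $x$ so that $P_n(z(x))$ has least valuation, say $k'\le k$. Then $p^{k'}\in\fP$, and $P_n$ vanishes modulo $p^{k'}$ on all of $z(X(S))$. Since $\ord_pM_n(S)\le\mu$, its content is divisible by $p^{k'-\mu}\in\fP$.
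\end{proof}

\subsection{A Generic Cocycle and Its Deformations}

For a fixed integer $r$, call an initial segment $(S^0,\dots,S^r)$ \emph{typical} if the conditional probability that the whole chain is good tends to $1$ along the ultrafilter. The segment $(S^0)$ is typical, and the members of a typical segment are good. By Markov's inequality we have the following property.
\begin{itemize}
\item[$(*)$] Any set of one-step extensions of a typical segment, whose proportion has a positive limit, contains a typical extension.
\end{itemize}
Choose a typical segment for which $\mathcal W=\mathcal W(S^r)$ has the largest possible dimension. Then $\mathcal W(S^{r+1})=\mathcal W$ for every typical extension.

By Lemma~\ref{solvable}, the reduced variety
\[
\widetilde{\mathcal W}=\{(\mathbf c,Y)\in\mathcal W\times\mathcal Y:\rho_{\mathbf c}(Y)=0\}
\]
dominates $\mathcal W$. By generic smoothness in characteristic $0$, there are $z\in V(S^r)$ and $Y$ such that $(\mathbf c(z),Y)$ is a point of $\widetilde{\mathcal W}$ at which the projection to $\mathcal W$ is smooth. We may also require that, for each $e$, we have $z_{e,\pi_{v_e}}\ne0$ for some $v_e\in S_e^0$ not dividing $p$.

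Put $\xi=\xi(z,Y)$. Let $T$ be the finite set of primes that divide $pN!$ or occur in the support of $z$. By Lemma~\ref{coh}(i) and induction on $a$, every $\xi_a$ factors through $G_T$. Let $\fn_\xi$ be $\fn\otimes\Kb$ with the action $g*m=\operatorname{Ad}(\xi(g))(gm)$. This is well defined because $\fn_j$ is central.

\begin{lemma}\label{tangent}
Let $v$ be the prime added to $S_e^r$ in a typical extension. There is a cochain $\kappa\in C^1(G_\Sigma,\fn_\xi)$ with first component $\kappa_1=h^{-1}[\pi_v]\,t_e$, such that $\partial\kappa$ takes values in $\fn_j\otimes\Kb$ and $\phi(\partial\kappa)=0$.
\end{lemma}

\begin{proof}
Let $z'$ be the basis vector $(e,\pi_v)$, and let $\varepsilon^2=0$. Since $\mathcal W(S^{r+1})=\mathcal W$, the point $\mathbf c(z+\varepsilon z')$ lies in $\mathcal W(\Kb[\varepsilon])$. By smoothness, there is a $Y'$ with $\rho(z+\varepsilon z',Y+\varepsilon Y')=0$. Lift $\xi$ and $\xi(z+\varepsilon z',Y+\varepsilon Y')$ to $U$ by taking the last component to be $0$, and write the second lift as $\exp(\varepsilon\kappa)\xi$. Its obstruction cocycle is $\Omega_j+\varepsilon\,\partial\kappa$, where $\Omega_j$ is that of $\xi$. The lemma follows.
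\end{proof}

\subsection{The Reciprocity Law}

Let $W=\operatorname{Hom}(\fn_\xi,\Kb(1))$. Its graded pieces are the modules $\fn_a^\vee\otimes\Kb(1-a)$. The piece with $a=1$ is a submodule $W_0$ with trivial action, and the piece with $a=j$ is a quotient $W/W'$. By Lemma~\ref{coh}(ii) and \eqref{choiceN},
\[
\dim\widetilde H^2(G_T,W')<\dim\fn_j .
\]
Hence there is a nonzero $\Lambda\in\fn_j^\vee\otimes\Kb$ such that $\theta\otimes\Lambda$ lifts to a cocycle $\psi\in Z^1(G_T,W)$ which is a coboundary at the primes above $p$. Define
\[
f(g)=\prod_{a=1}^{j-1}\bigl(g-\chi_p(g)^{-a}\bigr)\,\psi(g)\in W_0 .
\]

\begin{lemma}\label{reciprocity}
If $v$ is the prime added to $S^r_e$ in a typical extension, then $f(\operatorname{Frob}_v)(t_e)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{coh}(iii), at each $v'\in\Sigma$ we can write $\psi|_{G_{v'}}=\partial m_{v'}+\psi_{v'}$ with $m_{v'}\in W$. Here $\psi_{v'}=0$ if $v'\mid p$, and otherwise $\psi_{v'}$ is an unramified homomorphism to $W_0$. The image of $m_{v'}$ in $W/W'$ is $\theta_{v'}\otimes\Lambda$, because $H^0(G_{v'},\K(1-j))=0$.

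Take $\kappa$ as in Lemma~\ref{tangent}, and put $c=\Lambda(\partial\kappa)$. Then $\theta\cup c=\psi\cup\partial\kappa$, so in \eqref{phi} we may take $\eta=-\psi\cup\kappa$. The local cocycle at $v'$ becomes
\[
m_{v'}\cup\partial\kappa+\psi\cup\kappa=\partial(m_{v'}\cup\kappa)+\psi_{v'}\cup\kappa_1 .
\]
Its invariant is $0$ if $v'\mid p$. Otherwise, by local class field theory, it is
\[
\pm h^{-1}\ord_{v'}(\pi_v)\,\psi_{v'}(\operatorname{Frob}_{v'})(t_e).
\]
So all the terms with $v'\ne v$ vanish in $\Kb$, and by the ultrametric inequality so does their sum. Since $\phi(c)=0$, we get $\psi_v(\operatorname{Frob}_v)(t_e)=0$. Finally, the operator in the definition of $f(g)$ kills $(g-1)W$. Hence
\[
f(\operatorname{Frob}_v)=\prod_{a=1}^{j-1}(1-q_v^{-a})\,\psi_v(\operatorname{Frob}_v).\qedhere
\]
\end{proof}

\begin{lemma}\label{nonzero}
The function $f$ is a nonzero class function, and its translates span a finite-dimensional space.
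\end{lemma}

\begin{proof}
Let $\widehat W$ be the extension of $\Kb$ by $W$ defined by $\psi$. The operator $\prod_{a=0}^{j-1}(g-\chi_p(g)^{-a})$ kills $W$ and sends every lift of $1$ to $f(g)$. Since the action on $W_0$ is trivial, $f$ is a class function. It is a polynomial in $\chi_p^{-1}$ and the matrix coefficients of $\widehat W$, which gives the last assertion.

Let $\mathcal G$ be the Zariski closure of the image of the Galois group in $\operatorname{GL}(\widehat W)\times\mathbb G_m$, where the second coordinate is $\chi_p$. Since $\chi_p$ has infinite image, $\mathcal G=\mathcal R\rtimes\mathbb G_m$ with $\mathcal R$ unipotent. The torus grades $\widehat W$ with weights $0,-1,\dots,1-j$, and it grades $\operatorname{Lie}\mathcal R$. Let $\mathbf 1$ be a lift of $1$ of weight $0$. The algebra $\operatorname{Lie}\mathcal R$ maps $\widehat W$ into $W$ and strictly raises the weights on $W$. So its elements of weight at most $0$ kill $W$, and its elements of positive weight kill $\mathbf 1$.

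As $\theta\otimes\Lambda$ is not a coboundary, there is an element $\nu\in\operatorname{Lie}\mathcal R$ of weight $1-j$ with $\nu\mathbf 1\ne0$. The action in (P1) is unramified at $v_e$, while $\xi_1$ sends some element of the inertia group at $v_e$ to a nonzero multiple of $t_e$. The weight $1$ component of the logarithm of this element acts on the graded module of $W$ as a nonzero multiple of the transpose of $\operatorname{ad}t_e$. The $t_e$ generate the graded Lie algebra of $\fn$. Therefore some iterated bracket of $j-1$ of these components with $\nu$ is an element $\nu_0$ of weight $0$ with $0\ne\nu_0\mathbf 1\in W_0$. For $t\in\mathbb G_m$, the polynomial defining $f$ takes the value $\prod_{a=1}^{j-1}(1-t^{-a})\,\nu_0\mathbf 1$ at $t\exp(\nu_0)\in\mathcal G$. So it does not vanish identically on $\mathcal G$, and $f\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
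Choose $e$ such that $f(\cdot)(t_e)\ne0$, and compose this function with a $\K$-linear form on $\Kb$ that does not kill it. We obtain a nonzero $\K$-valued class function whose translates span a space of some finite dimension $l$. After scaling, it is represented by continuous functions $f_n\colon G_T\to\Z_p$ with nonzero reductions $\bar f_n$ modulo $p$.

Since $\fP\subseteq pO$, for almost all $n$ the function $\bar f_n$ is a class function and the matrix $(\bar f_n(gg'))_{g,g'}$ has rank at most $l$. Thus $\bar f_n$ factors through a subgroup $\Gamma$ of $\operatorname{GL}_l(\mathbb F_p)$. The supports of at most $l$ translates, forming a basis of the span of all translates, cover $\Gamma$. So the support of $\bar f_n$ has density at least $1/l$.

We have $|\Gamma|\le p^{l^2}$ and $B\ge(pD)^n$. The set $T$ has bounded size, and its primes have norm at most $2B$ for large $n$. By \eqref{cheb}, the proportion of primes $v$ of norm in $(B,2B]$ with $\bar f_n(\operatorname{Frob}_v)\ne0$ is at least $1/l-o(1)$ as $n\to\infty$. By $(*)$, some typical extension adds such a prime to $S^r_e$. This contradicts Lemma~\ref{reciprocity}.
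\end{proof}

\section{Two Consequences}

\subsection{A Bound for the Torsion in the $K$-Theory of $\OF$}

\begin{theorem}\label{main}
Assume GRH. For all $m,d\ge1$ there is a constant $C$ such that, for every number field $F$ of degree $d$ and every $Q\ge3$, the exponent $t$ and the order $t'$ of $K_m(\OF)_{\le Q}$ satisfy
\[
\log t\le(\log Q|D_F|)^C,\qquad\log t'\le Q\,(\log Q|D_F|)^C .
\]
\end{theorem}

\begin{proof}
For odd $m$ the torsion is bounded in terms of $m$ and $d$; see \cite[Sections~VI.8 and~VI.9]{Wei}. Let $m=2j-2$ with $j\ge2$. The field $F(\sqrt{-1})$ has absolute discriminant at most $4^dD_F^2$. By the projection formula, the kernel of the map from $K_m(\OF)$ to the $K$-group of its ring of integers is killed by $4$. We may therefore assume, for the bound on $t$, that $F$ is totally imaginary. By (G1), we must show that
\begin{equation}\label{goal}
\sum_{p\le Q}k_j(p)\log p\le(\log QD)^{O(1)}.
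\end{equation}

We argue by induction on $j$. Put $t_0=\prod_{2\le a<j}\prod_{p\le Q}p^{k_a(p)}$, so that $\log t_0\le(\log QD)^{O(1)}$. Take $N$ as in \eqref{choiceN} and $n$ as in Theorem~\ref{local}. Put
\[
y=(\log QD)^A,\qquad B=(3QDy)^n,\qquad S^0=(P_e)_{e\in\mathcal E},
\]
where $A$ is large in terms of $d$ and $j$. Then $y$ is large, $\log2B\le y^{\epsilon/2}$ and $|P_e|>d$. By \eqref{cheb}, the primes of the random chain are distinct with probability at least $1-1/(2n)$. When they are distinct, Theorem~\ref{density} applies to every $S^r$ with $\delta=n$, and we put $\Delta=t_0\prod_{r=0}^n\Delta_n(S^r)$. Otherwise we put $\Delta=t_0$. In both cases $\log\Delta\le(\log QD)^{O(1)}$.

For $p\le Q$, put $\mu=\lfloor2n\,\E\ord_p\Delta\rfloor$. Then $\mu\ge k_a(p)$ for $2\le a<j$. By Markov's inequality, $\ord_p\Delta\le\mu$ with probability at least $1-1/(2n)$. Theorem~\ref{local} gives $k_j(p)\le2n^2\,\E\ord_p\Delta$. The random integer $\Delta$ does not depend on $p$, so
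\[
\sum_{p\le Q}k_j(p)\log p\le2n^2\,\E\log\Delta .
\]
This proves \eqref{goal}.

For the order, let $F$ be arbitrary and put $L=F(\mu_p)$. For odd $p$, the group $K_m(\OF)/p\cong H^2(\OF[1/p],\mathbb F_p(j))$ injects into $H^2(\mathcal O_L[1/p],\mu_p)$. Its dimension is therefore at most the $p$-rank of the class group of $L$ plus $[L:\mathbb Q]$. For $p=2$ the same bound holds up to $O(d)$ by \cite[Sections~VI.8 and~VI.9]{Wei}. In all cases the $p$-rank of $K_m(\OF)$ is $O(\log3|D_L|)=O(p\log(p|D_F|))$. Multiplying by the bound for $\log t$ gives the bound for $\log t'$.
\end{proof}

\subsection{The Prime Factors of the Order}

\begin{corollary}\label{largest}
Assume GRH, and let $C$ be as in Theorem~\ref{main}.
\begin{enumerate}[label=(\roman*)]
\item For every $Q\ge3$, at most $2(\log Q|D_F|)^C$ primes $p\le Q$ divide the order of $K_m(\OF)_{\rm tors}$.
\item Let $P$ be the largest prime factor of $3\,|K_m(\OF)_{\rm tors}|$. Then the exponent of $K_m(\OF)_{\rm tors}$ is at most $\exp((\log P|D_F|)^C)$. In particular, for fixed $m$ and $d$, the exponent is quasi-polynomial in $|D_F|$ if and only if $P$ is.
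\end{enumerate}
\end{corollary}

\begin{proof}
The product of the primes in (i) divides $t$. For (ii), take $Q=P$.
\end{proof}

\begin{remark}
In the bound for the exponent, the size of $p$ enters only through Chebotarev's theorem, which forces the auxiliary primes to have norm at least a power of $p$. For this reason the method does not bound $P$. The unconditional estimates of \cite{So03,BEH,dlT} give $\log P\le|3D_F|^{O(1)}$, and Theorem~\ref{main} does not replace them for the largest primes.
\end{remark}

\end{document}
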